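\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{mainthm}[theorem]{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{org}{Organization of the Paper}
\newtheorem*{mainproof}{Proof of Main Theorem \ref{main}}

\def\rrr{\mathbb{R}}
\def\ccc{\mathbb{C}}
\def\zzz{\mathbb{Z}}
\def\qqq{\mathbb{Q}}
\def\d{\partial}
\def\eps{\varepsilon}
\def\E{\mathcal{E}}
\newcommand{\ty}[1]{\mathsf{#1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\curv}{curv}

\begin{document}

\title{Almost non-negatively curved manifolds of cohomogeneity three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed, simply-connected manifold with an isometric action of cohomogeneity at most three is rationally elliptic if its orbit space has diameter at most $1$ and curvature at least $-\eps_0^2$, where $\eps_0>0$ is a universal constant. This establishes the Bott Conjecture for almost non-negative curvature in cohomogeneity three, for every compact group and in every dimension. For circle actions on $4$-manifolds we obtain a gap version of a theorem of Harvey and Searle.
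\end{abstract}
\maketitle

\section{Introduction}

A closed manifold is almost non-negatively curved if it carries metrics of diameter at most $1$ whose lower sectional curvature bounds tend to $0$. The Bott Conjecture, as extended by Grove and Halperin, predicts that such a manifold $M$, if simply connected, is \emph{rationally elliptic}, that is, $\dim\pi_*(M)\otimes\qqq<\infty$. In dimension $4$ this amounts to $\chi(M)\le4$.

Harvey and Searle \cite{HS} proved this bound for $4$-manifolds on which the metrics are invariant under a circle action, and went on to show that the action preserves a metric of non-negative curvature. The orbit space of such an action is $3$-dimensional. We show that, for rational ellipticity, neither the group nor the dimension of the manifold needs to be restricted.

\begin{mainthm}\label{main}
There is a constant $\eps_0>0$ with the following property. Let a compact, connected Lie group $G$ act isometrically on a closed, simply-connected Riemannian manifold $M$, and suppose that
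\[\dim M/G\le3,\qquad \diam M/G\le1,\qquad \curv M/G\ge-\eps_0^2 .\]
Then $M$ is rationally elliptic.
\end{mainthm}

Lower curvature bounds and upper diameter bounds pass from $M$ to $M/G$. The theorem therefore applies to every almost non-negatively curved sequence of invariant metrics, and answers Question 4.4 of Searle \cite{Se} in cohomogeneity three. Cohomogeneity four includes the trivial action on a $4$-manifold, and we do not address it.

Rational ellipticity was known in cohomogeneity one by Grove and Halperin \cite{GH}, and for almost non-negative curvature in cohomogeneity two by Grove, Wilking and Yeager \cite{GWY}. The latter result underlies Bartel's classification \cite{Ba} of $T^{n-2}$ actions in dimensions $n\le6$. In cohomogeneity three, the closest results besides \cite{HS} are due to Khalili Samani and Radeschi. They treat \emph{non-negative} curvature when the action is \emph{infinitesimally polar} \cite{KR1}, and \emph{positive} curvature when the orbit space has \emph{no boundary} \cite{KR2}. The Main Theorem \ref{main} contains both statements, and it also covers $T^2$ actions on $5$-manifolds and $T^3$ actions on $6$-manifolds. For general $G$ one cannot ask for an invariant metric of non-negative curvature, as the cohomogeneity one Kervaire spheres show \cite{GVWZ,ST}.

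We use the angle counts of Hsiang and Kleiner \cite{HK}, Kleiner \cite{K} and Searle and Yang \cite{SY}, the branched covers of Grove and Wilking \cite{GW}, and repeated doubling as in \cite{HS}. The idea of transferring a count of geodesics between manifolds with the same orbit space comes from \cite{KR1}. The main difficulty is the presence of non-orbifold points on the boundary. To deal with them we prove a rigidity statement for four singular points which survives collapse (Lemmas \ref{tetra} and \ref{four}), and a transfer principle which needs only a stratified homeomorphism of orbit spaces (Proposition \ref{model}).

\begin{mainproof}
Multiplying by copies of a small round $S^2$ with its circle action, rescaling, and decreasing $\eps_0$, we may assume that $X=M/G$ is $3$-dimensional. Call the $2$-dimensional strata of $X$ faces. There are three cases: Case 1, where $\d X=\emptyset$; Case 2, where two faces have disjoint closures; and Case 3, where $\d X\neq\emptyset$ and the closures of any two faces meet. They are settled in Propositions \ref{case1}, \ref{case2} and \ref{case3}. \qed
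\end{mainproof}

The same estimates give the full conclusion of \cite{HS} from a single metric, with a hypothesis on the orbit space alone.

\begin{corollary}
Let $S^1$ act isometrically and effectively on a closed, simply-connected Riemannian $4$-manifold $M$. If $X=M/S^1$ has $\diam X\le1$ and $\curv X\ge-\eps_0^2$, then $M$ admits an invariant metric of non-negative curvature.
\end{corollary}

\begin{proof}
By Fintushel \cite{F}, $\d X$ consists of fixed points, and the exceptional orbits form arcs joining distinct isolated fixed points. If $\d X$ is disconnected, the proof of Proposition \ref{case2} shows that $X=S^2\times[0,1]$, with no interior singularities. If $\d X$ is connected and non-empty, Section \ref{s:case3} shows that $X$ is a ball with at most two isolated fixed points and at most one arc.

If $\d X=\emptyset$, there are at most four fixed points by Proposition \ref{five}. Let $c$ be a closed singular curve. Applying that proposition to the universal cover of the double branched cover over $c$ shows that the deck group has order at most $2$, so $c$ is unknotted by \cite[Theorem C]{GW}. It also shows that $c$ contains all fixed points, unless it contains two and misses exactly one. That configuration is excluded by \cite[Lemma 5.1]{F}.

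These are the restrictions from which the invariant metric is obtained in \cite[Sections 4 and 5]{HS}, by way of \cite{GW,GG}, with no further use of curvature.
\end{proof}

\begin{org}
Section \ref{s:prelim} collects background material. Section \ref{s:alex} contains the comparison geometry, and Section \ref{s:crit} gives two criteria for rational ellipticity in terms of the orbit space. The three cases occupy Sections \ref{s:case1}, \ref{s:case2} and \ref{s:case3}.
\end{org}

\section{Preliminaries}\label{s:prelim}

From now on $G$ and $M$ are as in the Main Theorem \ref{main}, and $X=M/G$ has dimension $3$, diameter at most $1$ and $\curv\ge-\eps^2$. We write $o(1)$ for a quantity which tends to $0$ with $\eps$, uniformly in $G$ and $M$. All statements are made for $\eps$ below a universal constant.

\subsection{Transformation Groups}

Let $H$ be a principal isotropy group. For $x\in X$, let $G_x$ and $V_x$ be the isotropy group and slice representation at a point above $x$. The space of directions $\Sigma_x=S(V_x)/G_x$ is called the \emph{link} of $x$. Connected strata of dimension $0$, $1$ and $2$ are called \emph{vertices}, \emph{edges} and \emph{faces}. An edge has \emph{label} $m$ if it is interior with cone angle $2\pi/m$, or lies in $\d X$ with dihedral angle $\pi/m$.

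We call $x$ \emph{small} if $V_x$ is not polar. Away from the small points, $X$ is a Riemannian orbifold and horizontal geodesics project to orbifold geodesics \cite{LT}.

\begin{lemma}\label{top}
The space $X$ is homeomorphic to $S^3$ with finitely many open balls removed. The set $X^\circ$ of orbits of maximal dimension is simply connected as an orbifold. In particular, it is orientable and has no mirrors.
\end{lemma}

\begin{proof}
The first claim follows from \cite[IV.4.7]{Br} and the Poincar\'e Conjecture. For the second (cf.\ \cite{L}), the fundamental group of the preimage of $X^\circ$ is normally generated by meridians of singular strata of codimension $2$. Each meridian lies in a single orbit, so it is killed by the surjection onto $\pi_1^{\rm orb}(X^\circ)$.
\end{proof}

For positive integers $s,t$, let $\Sigma_{s,t}$ be the quotient of $S^3$ by $\{(z,w)\in T^2: z^sw^t=1\}$. Its metric is
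\begin{equation}\label{e:spindle}
dr^2+\phi(r)^2d\theta^2,\qquad \phi(r)=\frac{\sin r\cos r}{\sqrt{s^2\cos^2r+t^2\sin^2r}}\le\frac1{s+t},
\end{equation}
where $r\in[0,\pi/2]$ and $\theta\in\rrr/2\pi\zzz$. Its two \emph{poles} have labels $s$ and $t$, and $\Sigma_{1,1}=S^2(1/2)$.

The representations of connected groups with cohomogeneity three were classified by Straume \cite{St}; see also \cite[Section 3.3]{GL} and, for the case without boundary, \cite{KR2}. By Lemma \ref{top}, $G_x/G_x^0$ acts on $S(V_x)/G_x^0$ preserving orientation. This gives the following list.

\begin{lemma}\cite{St}\label{links}
\begin{enumerate}
\item If $x$ is interior and not small, then $x\in X^\circ$, and $\Sigma_x$ is the quotient of the unit sphere by a finite rotation group.
\item If $x$ is interior and small, then $G_x^0$ acts on $V_x=\rrr^4$ through a circle. The link is some $\Sigma_{s,t}$, or the quotient of $\Sigma_{1,1}$ by a finite rotation group.
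\item If $x\in\d X$, then $\Sigma_x$ is the quotient of the disk $S(V_x)/G_x^0$ by a finite rotation group. If $x$ is not small, the disk is a hemisphere, lune or triangle of curvature $1$, with labels in $\{2,3,4,6\}$. If $x$ is small, the disk has one of four types:
\begin{itemize}
\item[$\ty O$:] a hemisphere of $S^2(1/2)$;
\item[$\ty P$:] half of $\Sigma_{1,2}$, with a single corner, of label $2$;
\item[$\ty Q$:] a lune in $S^2(1/2)$, with two corners of label $2$;
\item[$\ty R$:] a triangle in $S^2(1/2)$ with at least two right angles.
\end{itemize}
\end{enumerate}
\end{lemma}

If the rotation group in (3) is non-trivial, then $x$ is an end of an interior edge, and the disk is a hemisphere, a lune or an octant. We keep the name $\ty O$ for quotients of $\ty O$, and name three further types:
\begin{itemize}
\item[$\ty D$:] a lune of curvature $1$ modulo $\zzz_2$;
\item[$\ty Q'$:] the lune $\ty Q$ modulo $\zzz_2$;
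\item[$\ty T$:] an octant, of curvature $1$ or $4$, modulo $\zzz_3$.
\end{itemize}
The boundary vertices which meet exactly one boundary edge are those of types $\ty P$, $\ty D$, $\ty Q'$ and $\ty T$.

Every vertex has a link of diameter at most $\pi/2$. The doubles of $\ty R$ and $\ty Q'$ have diameter at most $\pi/4$. With $\theta_0=\arcsin(1/\sqrt3)\in(\pi/6,\pi/4)$, the inradii satisfy
\begin{equation}\label{e:inrad}
\operatorname{inrad}\ty P,\ \operatorname{inrad}\ty Q'\le\pi/6,\qquad
\operatorname{inrad}\ty D\le\pi/4,\qquad \operatorname{inrad}\ty T\le\theta_0 .
\end{equation}
For $\ty P$ this follows from \eqref{e:spindle}. Moreover $\diam\ty T\le\pi/2-\theta_0$. Indeed, unit vectors $u,v\in\rrr^3$ with non-negative coordinates satisfy $\sum_\sigma\langle u,\sigma v\rangle^2\ge1$, where $\sigma$ runs over the three cyclic permutations.

\subsection{Alexandrov Spaces}

Comparison angles are always Euclidean. If $\curv\ge-\eps^2$, then each angle of a triangle with sides of length $o(1)/\eps$ is at least its comparison angle minus $o(1)$. The distance $f$ to the boundary satisfies
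\begin{equation}\label{e:conc}
f''\le\eps^2f
\end{equation}
in the barrier sense along geodesics in the interior \cite{P,AB}. We also use Petrunin's theorem \cite{Pe}: if a geodesic space has $\curv\ge\kappa$ locally, then its completion has $\curv\ge\kappa$.

\subsection{Rational Homotopy}

Call a connected closed manifold \emph{elliptic} if $\sum_{i\ge2}\dim\pi_i\otimes\qqq$ is finite. We need three facts.
\begin{enumerate}
\item[(R1)] Homogeneous spaces and cohomogeneity one manifolds are elliptic. A union of two disk bundles of rank at least $2$ along their common boundary is elliptic if one of the two bases is. This holds because the inclusion of the common boundary has a nilpotent homotopy fiber with finite-dimensional rational homotopy \cite{GH}.
\item[(R2)] If $M$ is simply connected and not elliptic, then $\sum_{i\le k}\dim\pi_i(M)\otimes\qqq$ grows exponentially in $k$ \cite[\S33]{FHT}.
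\item[(R3)] If $M$ is closed and simply connected, there is a $C$ such that, for $i\geq1$, every $i$-dimensional homology class of the space of paths between two points is carried by paths of length at most $Ci$ \cite{Gr,Pa}.
\end{enumerate}

\section{Orbit spaces of almost non-negative curvature}\label{s:alex}

Remove the edges and vertices from $X$, take a connected orbifold covering of the result, and complete it. We call the resulting space $Y$ a \emph{cover} of $X$ if it is finitely branched at every point, and the total angle is at most $2\pi$ around each interior edge and at most $\pi$ at each boundary edge. A point of $Y$ is \emph{small} if it lies over a small point. We use the following covers.
\begin{itemize}
\item The $d$-fold cyclic cover $X_d(c)$ branched over $c$, and its universal cover. Here $c$ is a simple closed curve, or an arc with ends on $\d X$, made of interior edges with labels at least $d$.
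\item Spaces obtained by reflecting a cover in some of its faces, such as the double $DX$.
\item The development $Y_\Theta$, glued from copies of $X$ indexed by a Coxeter group $\Theta$. Here each face is assigned a generator, and faces with distinct generators $s,s'$ may meet only along edges of label at least $m_{ss'}$.
\end{itemize}

The next lemma is a variant of the branched covering lemma of \cite{GW}.

\begin{lemma}\label{cover}
Every cover $Y$ has $\curv\ge-\eps^2$. The link of each small point of $Y$ has a non-contracting map into $S^2(1/2)$. In particular, any three directions at a small point have perimeter at most $\pi$.
\end{lemma}

\begin{proof}
After doubling we may assume $\d Y=\emptyset$. Each link is then a closed surface of curvature at least $1$ with cone angles at most $2\pi$. The set $Y_0$ of points whose link is the unit sphere is a Riemannian manifold with $\sec\ge-\eps^2$.

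Suppose that a shortest path between points of $Y_0$ first leaves $Y_0$ at $z$. Its incoming direction is a smooth point of $\Sigma_z$, and has a point at distance $\pi$. This forces $\Sigma_z$ to be the unit sphere, a contradiction. So $Y_0$ is convex, and Petrunin's theorem applies.

By Lemma \ref{links}, the link of a small point either has $\curv\ge4$ or is a $d$-fold cyclic cover of some $\Sigma_{s,t}$ with $d\le\min(s,t)$. In the first case use the inverse of the exponential map at a smooth point. In the second use the coordinates \eqref{e:spindle}, noting that $d\,\phi(r)\le\sin r\cos r$.
\end{proof}

\begin{lemma}\label{tetra}
Let $p_1,\dots,p_4$ be distinct points of a cover, and let $\delta$ be the largest distance between them. Suppose that at each $p_i$ the three comparison angles add up to at most $\pi+o(1)$. Then each of these sums is $\pi+o(1)$, and opposite edges of the tetrahedron $p_1p_2p_3p_4$ have the same length up to $o(1)\delta$.
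\end{lemma}

\begin{proof}
The twelve angles add up to $4\pi$, which gives the first claim. Place the comparison triangle of $p_1p_2p_3$ in the plane and attach the other three comparison triangles outward along its sides. Let $a_i$ be the copy of $p_4$ opposite $p_i$.

The segments $p_1a_2$ and $p_1a_3$ both have length $|p_1p_4|$, and they make an angle $\pi+o(1)$. So, up to errors $o(1)\delta$, we have $p_1=(a_2+a_3)/2$ and $|a_2-a_3|=2|p_1p_4|$. The same holds at $p_2$ and $p_3$. Hence $p_2-p_3=(a_3-a_2)/2$, and $|p_2p_3|=|p_1p_4|$, up to such errors.
\end{proof}

By Lemma \ref{cover}, the hypothesis holds for any four small points at bounded distances.

\begin{proposition}\label{five}
A cover has at most four small points.
\end{proposition}

\begin{proof}
If there are any small points, every point of the connected space $Y$ is within distance $1$ of one. So if there are at least five, we can choose five whose diameter $\delta$ is universally bounded.

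By Lemma \ref{tetra}, disjoint pairs among these points are at the same distance up to $o(1)\delta$. Disjointness makes the ten pairs into a connected graph, so all ten distances are $(1+o(1))\delta$. At any one of the points we thus find four directions with mutual angles at least $\pi/3-o(1)$. By Lemma \ref{cover}, they give four unit vectors in $\rrr^3$ with mutual inner products at most $-1/2+o(1)$. The squared norm of their sum is then at most $4-6+o(1)<0$, which is absurd.
\end{proof}

\begin{lemma}\label{four}
Suppose that a cover has four small points. Then the link of each of them has diameter greater than $\pi/4$, and the link of every other point has diameter greater than $\pi/2$.
\end{lemma}

\begin{proof}
The first claim holds because the angle sums are $\pi+o(1)$. Suppose that the second fails at a point $x$, along a sequence with $\eps\to0$. Let $p_1$ be the small point nearest to $x$, and put $r=|xp_1|$.

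Map the directions from $p_1$ to $p_2,p_3,p_4,x$ into $S^2(1/2)$, rescale to the unit sphere, and pass to limits $v_2,v_3,v_4,w$. The $v_j$ have perimeter $2\pi$ by Lemma \ref{tetra}. Hence $\sum\lambda_jv_j=0$ for some $\lambda_j\ge0$, not all zero, and the angle between $v_j$ and $v_k$ is twice the limit of the comparison angle $p_jp_1p_k$.

Suppose $\langle w,v_j\rangle\ge0$. In the limit, the comparison triangle of $xp_1p_j$ has angle at most $\pi/4$ at $p_1$, no larger an angle at $p_j$, and angle at most $\pi/2$ at $x$. Equality must hold throughout, so
\begin{equation}\label{e:iso}
\langle w,v_j\rangle=0,\qquad |xp_j|/r\to1,\qquad |p_1p_j|/r\to\sqrt2 .
\end{equation}
Thus $\langle w,v_j\rangle\le0$ for all $j$, and \eqref{e:iso} holds whenever $\lambda_j>0$.

If only $\lambda_j$ and $\lambda_k$ are positive, then $v_j=-v_k$, and so $|p_jp_k|/r\to2$. The angle $p_jxp_k$ then tends to $\pi$, a contradiction.

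If all three are positive, then by Lemma \ref{tetra} all six distances $|p_ip_j|$ are asymptotic to $\sqrt2\,r$. A limit of the links $\Sigma_x$ then has four points at mutual distance $\pi/2$. This limit has $\curv\ge1$, diameter $\pi/2$ and dimension at most $2$. In such a space, the points at distance $\pi/2$ from a given point form a convex set of smaller dimension. By induction there are at most three points at mutual distance $\pi/2$, again a contradiction.
\end{proof}

\begin{lemma}\label{crit}
Let $Y$ be $X$ or $X_2(c)$, with $\d Y\ne\emptyset$. Suppose that $Y$ has two interior small points $p,p'$, and that $x\ne p,p'$ lies over an interior vertex of $X$. Then $\diam\Sigma_x\ge\pi-o(1)$.
\end{lemma}

\begin{proof}
The function $f=\dist(\cdot,\d Y)$ is pulled back from $X$, where vertices have links of diameter at most $\pi/2$. So all directional derivatives of $f$ at $p$, $p'$ and $x$ are non-positive. By \eqref{e:conc}, the initial derivative of $f$ along a shortest path between two of these points is at least $-o(1)$.

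Hence the directions from $p$ to $p'$ and to $x$ both make angles at least $\pi/2-o(1)$ with a shortest path from $p$ to $\d Y$. By the perimeter bound, the angle between them is $o(1)$. The same holds at $p'$, so the angle at $x$ is at least $\pi-o(1)$.
\end{proof}

Suppose now that the boundary of a cover $Y$ contains two disjoint sets $A_0,A_1$, each a union of closed faces. Reflecting repeatedly in them gives a cover $\hat Y$. It is a chain of copies of $Y$, separated by \emph{walls}.

\begin{lemma}\label{chain}
In this situation $Y$ has no small points. Suppose also that $\diam Y\le2$, and let $W^+,W^-$ be walls on opposite sides of $Y$, at distance $\eps^{-1/2}+O(1)$ from it. Then at every $x\in Y$, any shortest paths to $W^+$ and to $W^-$ make an angle $\pi-o(1)$ in $\hat Y$.
\end{lemma}

\begin{proof}
The first claim follows from Proposition \ref{five}. Every path from $W^-$ to $W^+$ crosses $Y$, so it has length at least $\dist(x,W^-)+\dist(x,W^+)-4$. The second claim follows by comparison.
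\end{proof}

\begin{lemma}\label{growth}
Suppose that $X$ has no small points or interior edges, and is combinatorially a simplex or a prism. Then the Coxeter group defined by its labels is a product of spherical and Euclidean groups.
\end{lemma}

\begin{proof}
By the Bishop--Gromov inequality in $Y_\Theta$, the exponential growth rate of $\Theta$ is $1+o(1)$. For simplices, and for prisms with at most four sides, only finitely many groups occur, and those not of the stated kind grow exponentially. For a prism with at least five sides, assign the same generator to all but four consecutive sides. This gives a development whose group is the product of $D_\infty$ with the right-angled pentagon group, which also grows exponentially.
\end{proof}

\section{Two criteria for rational ellipticity}\label{s:crit}

A homeomorphism between $3$-dimensional orbit spaces which preserves strata and the isometry types of links will be called a \emph{matching}. Matchings can be smoothed as follows. Every symmetry of the stratification of a link in Lemma \ref{links} is realized by an isometry, so one may start with isometries of tangent cones, in slice coordinates, near the vertices. One then extends over neighborhoods of the edges and faces, and over the remainder. There is no obstruction, since smoothings are unique in dimensions at most three. The result is an orbifold diffeomorphism away from the small points. We smooth product structures in the same way.

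\subsection{Splittings}

Call a direction at $x$ \emph{linear} if the corresponding orbit is the unit sphere of a subspace of $V_x$. The following directions are linear:
\begin{itemize}
\item the poles of $\Sigma_{s,t}$, the corner of $\ty P$ and its antipode, the corners of $\ty Q$, and the boundary directions of $\ty O$ when no interior edge ends there;
\item at points which are not small, the center of a hemisphere modulo $\zzz_n$, the boundary directions of a hemisphere modulo $\zzz_2$, the midpoints of the sides of a right-angled lune, the corners of an octant, and the corner of $\ty D$.
\end{itemize}
Each direction in the first group is the only one at distance $\pi/2$ from some other direction, so its orbit is the sphere of an orthogonal complement. For the second group, use the splitting of a polar representation into irreducible summands.

A \emph{core} is a subset of $X$ of one of three kinds:
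\begin{itemize}
\item a point;
\item an arc whose interior lies in one stratum, and which leaves both ends radially in linear directions;
\item a closed face which has no small points, does not meet itself, and meets other faces only at right angles.
\end{itemize}
The preimage of a core is a closed submanifold of $M$. We say that $X$ \emph{splits along} disjoint cores $B_0,B_1$ if the complement of small neighborhoods of them is, as a stratified space, the product of either frontier with an interval.

\begin{proposition}\label{split}
If $X$ splits along two cores, one of which is a point or an arc, then $M$ is elliptic.
\end{proposition}

\begin{proof}
The interval direction lifts, locally and hence globally, to an invariant vector field. So $M$ is a union of disk bundles over the preimages of the cores. One of these is homogeneous or of cohomogeneity one, and (R1) applies.
\end{proof}

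\subsection{Models}

A \emph{model} is a $3$-dimensional quotient $X'=N/K$, where $N$ is a compact normal homogeneous space and $K$ is a compact group of isometries, possibly disconnected. When $X$ is isometric to $X'$, the next result is contained in \cite{KR1}. Lifting metrics by Mendes' theorem goes back to work on polar actions \cite{GZ}. The new point is the lift at the small points.

\begin{proposition}\label{model}
If $X$ matches a model, then $M$ is elliptic.
\end{proposition}

\begin{proof}
Identify $X$ with $X'$ by a smoothed matching.

\emph{Step 1: lifting the metric.} We work with metrics on cotangent bundles, so that passing to the quotient is a linear operation. Mendes \cite[Theorems 1.1 and 1.2]{Me} showed that, for a polar action, every Weyl-invariant symmetric $2$-tensor on a section extends to an invariant tensor, and every such metric extends to an invariant metric with the same section. Apply this in slices, average over components of isotropy groups, and use partitions of unity. It follows that, away from the small points, smooth metrics and symmetric bivector fields on $X$ lift to $M$.

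At a small point $x$ we have identified the cones $V_x/G_x$ and $V'/K_x$, where $V'$ is the slice in $N$. In normal coordinates, the metric of $X'$ is the quotient of a smooth invariant metric $B'(v)=B'_0+O(|v|^2)$ on $V'$, with $B_0'$ Euclidean. On the annulus $1/4<|v|<4$, let $b_j$ be the quotient of $B'(2^{-j}v)-B'_0$. Every $C^m$-seminorm of $b_j$ is $O(4^{-j})$.

Passing to the quotient is a continuous surjection between Fr\'echet spaces of bivector fields over the annulus. By the open mapping theorem, $b_j$ has an invariant lift $a_j$ to the annulus in $V_x$ whose $C^2$-norm on $1/2\le|v|\le2$ is $O(4^{-j})$. Let $\chi(2^j|v|)$ be a dyadic partition of unity, and let $B_0$ be the Euclidean metric of $V_x$. Then
\[B(v)=B_0+\sum_{j\ge j_0}\chi(2^j|v|)\,a_j(2^jv)\]
is an invariant $C^{1,1}$ metric near $0\in V_x$, smooth away from $0$, with the required quotient. It induces such a metric on $G\times_{G_x}V_x$.

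Patching these together, we obtain an invariant $C^{1,1}$ metric $g$ on $M$, smooth off the small orbits, with quotient $X'$. Truncating the sums gives smooth invariant metrics $g_J$ which converge to $g$ in $C^1$ and equal $g$ outside shrinking neighborhoods of the small orbits.

\emph{Step 2: counting geodesics.} Choose $q\in M$ and $q'\in N$ over the same principal point of $X$, and identify their horizontal spaces with $\rrr^3$. Let $E,E'\colon\rrr^3\to X$ be the projections of the two exponential maps. The exponential map of a compact group with bi-invariant metric is $1$-Lipschitz, hence so is $E'$.

Along each ray, $E$ and $E'$ follow the same orbifold geodesic until it meets a small point. By Sard's theorem, applied to the normal exponential maps of the small orbits in $N$, we can choose $q'$ so that only countably many rays meet small points. Their images under $E$ and $E'$ are null sets.

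By the area formula, for each $L\geq 1$ there is therefore a principal point $x$ outside these null sets which is a regular value of $E'$ and has at most $CL^3$ preimages of norm at most $L+1$. Here $C$ is independent of $L$. Fix $p\in M$ above $x$. These preimages correspond bijectively to the $g$-geodesics of length at most $L+1$ which leave $G(q)$ perpendicularly and end at $p$. All of these geodesics are non-degenerate and miss the small orbits.

For large $J$, every such $g_J$-geodesic of length at most $L$ is one of them. Otherwise a limit would be a $g$-geodesic of this kind meeting a small orbit. By Morse theory, the space of paths from $G(q)$ to $p$ of $g_J$-length less than $L$ has the homotopy type of a complex with at most $CL^3$ cells.

\emph{Step 3: homotopy groups.} Let $\mathcal P$ be the space of pairs $(h,\gamma)$, with $h\in G$ and $\gamma$ a path from $hq$ to $p$. It is a principal $H$-bundle over the space of paths from $G(q)$ to $p$. So its part $\mathcal P^L$ of length less than $L$ has total Betti number $O(L^3)$.

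Also $\mathcal P\simeq\Omega(M_G)$, where $M_G=EG\times_GM$, and the subspace $\{h=e\}$ corresponds to $\Omega M$. For large $i$ the composite
\[\pi_i(\Omega M)\otimes\qqq\to\pi_i(\mathcal P)\otimes\qqq\to H_i(\mathcal P;\qqq)\]
is injective. This is because $BG$ has finite-dimensional rational homotopy, and the rational Hurewicz map of a loop space is injective.

By (R3), for $i\le k$ the image comes from $\mathcal P^{L}$ with $L=O(k)$. The constant is uniform in $p$ and $J$, since the $g_J$ are uniformly bi-Lipschitz. Thus $\sum_{i\le k}\dim\pi_i(M)\otimes\qqq=O(k^3)$, and (R2) completes the proof.
\end{proof}

We will use the following models, and their quotients by subgroups of the symmetry groups indicated.

\begin{enumerate}
\item[(M1)] The spaces $S^3$, $S^2\times S^1$ and $T^3$, with their finite groups of isometries.

\item[(M2)] The suspension $S^4/S^1$ of $\Sigma_{1,1}$, with symmetry group $\zzz_2\times O(3)$.

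\item[(M3)] For $k=3$ or $4$, the quotient of $S^5\subset\ccc^3$ or $S^3\times S^3\subset\ccc^4$ by $\{t\in T^k:\prod t_i^{a_i}=1\}$. The functions $|z_i|^2$ and $\prod z_i^{a_i}$ identify it with the join $\d\Pi*S^1\cong S^3$, where $\Pi$ is a $k$-gon. The side $z_i=0$ has label $a_i$, where label $1$ means that it is not singular. The vertices of $\Pi$ are the small points, with links $\Sigma_{a_i,a_{i+1}}$. The symmetry group is the product of the group of label-preserving symmetries of $\Pi$ with $O(2)$.

\item[(M4)] The quotient $(S^2)^3/SO(3)$. The three inner products $x,y,z$ and the determinant $w$ identify it with the star-shaped sphere
\[w^2=1+2xyz-x^2-y^2-z^2,\qquad |x|,|y|,|z|\le1 .\]
Its only singularities are four points with link $\Sigma_{1,1}$, which form a regular tetrahedron in $\{w=0\}$. Signed permutations of the three vectors act linearly, as $S_4\times O(1)$.

\item[(M5)] The quotient of $SU(3)/SO(3)$, the space of symmetric matrices $A\in SU(3)$, by the action $A\mapsto kAk^T$ of $T^2\rtimes S_3$. The quotient by $T^2$ is a $3$-sphere, by Lemma \ref{top}. In it, the diagonal matrices form a vertex with isotropy group $\zzz_2^2$. The block diagonal matrices form three edges of label $2$, running from this vertex to three points with link $\Sigma_{1,2}$. All other orbits are principal. The group $S_3$ permutes the three coordinates of the slice at the identity, so the transpositions are reflections. The model is therefore a ball with two faces meeting along a circle of label $3$, and with one more edge, which runs from a vertex on this circle to a point of type $\ty P$.
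\end{enumerate}

\section{Case 1: The orbit space has no boundary}\label{s:case1}

\begin{proposition}\label{case1}
If $\d X=\emptyset$, then $M$ is elliptic.
\end{proposition}

\begin{proof}
Here $X\cong S^3$ has $k\le4$ small points, by Proposition \ref{five}. At a small point, the image of $G_x$ in $O(4)$ normalizes a circle without fixed vectors, so it lies in $SO(4)$. It also preserves the orientation of the link, so it centralizes the circle. An element of the image which fixes a principal vector fixes a hyperplane, and is therefore trivial.

Hence the kernel of every slice representation is conjugate to $H$, and $M=G\times_{N(H)}M'$, where $M'$ is the set of points at which this kernel is $H$. Put $\Gamma=N(H)/H$ and $Z=E\Gamma\times_\Gamma M'$. We have fibrations
\[BH\to M_G\to Z,\qquad M\to M_G\to BG .\]
So $Z$ is simply connected, and it suffices to show that $\pi_*(Z)\otimes\qqq$ is finite-dimensional.

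Away from the small points the isotropy groups in $\Gamma$ are finite, so $Z\to X$ induces isomorphisms in rational cohomology there. If $k=0$, then $Z$ is a rational $3$-sphere and we are done.

Otherwise, the preimage of a ball around the $i$th small point has rational cohomology $\qqq[u_i]$, with $\deg u_i=2$. By the Gysin sequence, $u_i$ restricts non-trivially to the boundary $2$-sphere. After scaling the $u_i$, the Mayer--Vietoris sequence identifies $H^*(Z;\qqq)$ with the following subring of $\prod_i\qqq[u_i]$:
\[\qqq\cdot1\ \oplus\ \Big\{(c_iu_i)_i:\sum c_i=0\Big\}\ \oplus\ \bigoplus_{j\ge2}\ \prod_i\qqq u_i^j .\]
For $k=1$ this ring is $\qqq[a,b]/(a^3-b^2)$, and for $k=2$ it is $\qqq[a,b]/(b(b-a^2))$. For $k=3$ it is the homogeneous coordinate ring of three points on a line. For $k=4$ it is that of four points in general position in the plane, which are cut out by two conics.

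In each case the ring is an evenly graded complete intersection. Its Koszul complex is then a finitely generated Sullivan model of $Z$ \cite{FHT}.
\end{proof}

\section{Case 2: Two faces are disjoint}\label{s:case2}

\begin{proposition}\label{case2}
If $X$ has two disjoint closed faces $F_0$ and $F_1$, then $M$ is elliptic.
\end{proposition}

\begin{proof}
Apply Lemma \ref{chain} with $Y=X$ and $A_i=F_i$, and let $W^+$ lie beyond $F_1$. There are no small points.

Let $x\in F_0$, and take for $W^-$ the mirror image of $W^+$ in $F_0$. We find that each direction from $x$ to $W^+$ is at distance at least $\pi/2-o(1)$ from the part of $\d\Sigma_x$ belonging to $F_0$. By Lemma \ref{links} and \eqref{e:inrad}, this is possible only if $F_0$ has a single sheet at $x$, which meets any other face at a right angle. So $F_0$ is a core, and the directions to $W^+$ are almost normal to it. The same holds for $F_1$ and $W^-$. Let $B_0,B_1\subset M$ be the preimages of the two faces.

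At a point of $M\setminus(B_0\cup B_1)$, every horizontal lift of a direction to $W^+$ is almost opposite to every lift of a direction to $W^-$. So the lifts of directions to $W^+$ lie within $o(1)$ of one another. By semiconcavity of the distances to the walls, they are almost radially outward near $B_0$, and almost radially inward near $B_1$.

A partition of unity now gives an invariant vector field on $M\setminus(B_0\cup B_1)$, radial near $B_0$ and $B_1$, along which the distance to $W^+$ decreases at a definite rate. Hence $M$ is a union of disk bundles over $B_0$ and $B_1$, and $X\cong F_0\times[0,1]$.

By Lemma \ref{top}, $F_0$ is a sphere with at most two cone points, or a disk without cone points. Suppose that it is a sphere, or a disk with at most two corners. Then $B_0$ is a union of disk bundles over two orbits, and we apply (R1) twice. Otherwise $X$ is a prism. By Lemma \ref{growth} it matches a finite quotient of $S^2\times S^1$ or $T^3$, and Proposition \ref{model} applies.
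\end{proof}

\section{Case 3: Any two faces meet}\label{s:case3}

In this section $\d X\ne\emptyset$ and any two closed faces meet. Thus $X$ is a ball. Let $\ell$ be the number of faces.

Call a boundary edge with the same face on both sides a \emph{hair}. The other boundary edges form a graph, the \emph{skeleton}, which has no vertices of valence one. The skeleton is connected, and no two faces share two of its maximal arcs. Indeed, in either event a simple closed curve in $\d X$ would separate two faces. Since the dual graph is complete and planar, the skeleton is empty, a circle, a theta graph or the $1$-skeleton of a tetrahedron, for $\ell=1,2,3,4$ respectively.

The hairs form trees, each of which meets the skeleton in at most one point, its \emph{foot}. The other ends of a tree are called \emph{free}, and they have type $\ty P$, $\ty D$, $\ty Q'$ or $\ty T$.

Let $\Theta$ be the Coxeter group with one generator for each face, in which $m_{ss'}$ is the least label of an edge between the two faces. Let $\Theta_x$ be the subgroup generated by the faces through $x$. Proposition \ref{five}, applied to $Y_\Theta$, gives
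\begin{equation}\label{e:count}
\sum_{x\text{ small}}[\Theta:\Theta_x]\le4,\qquad\text{where }[\Theta:\Theta_x]\ge2^{\ell-j}\text{ if $x$ lies on $j$ faces.}
\end{equation}
In particular there are at most two interior small points. Let $\E$ be the union of the interior edges and interior vertices.

\begin{lemma}\label{interior}
If there is no interior small point, then $\E=\emptyset$. Otherwise the small points are the only interior vertices, and their links have the form $\Sigma_{s,t}$. Moreover, $\E$ lies on an unknotted arc, with ends on $\d X$, which passes through the small points along their poles.
\end{lemma}

\begin{proof}
Let $c$ be a simple closed curve in $\E$, or an arc in $\E$ with both ends on $\d X$. Suppose that $c$ has no interior small point. We claim that $c$ has a \emph{bend}, that is, an interior vertex at which its two edges do not both have label $2$. If not, then $c$ is a single edge or all its labels are $2$. Linking with $c$ then gives a non-trivial cyclic quotient of $\pi_1^{\rm orb}(X^\circ)$, contrary to Lemma \ref{top}.

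At a bend, the link in $X_2(c)$ has diameter at most $4\pi/5$. If the vertex has labels $(2,2,n)$, this link is a doubled triangle with sides $\pi/2,\pi/2,2\pi/n$, where $n\ge3$. For the other vertices, every point of the link is within $\arccos(1/3)<2\pi/5$ of a branch point.

If $c$ is closed, then $X_2(c)$ has two boundary components. By Lemma \ref{chain}, $c$ has neither a small point nor a bend, which is impossible. So $\E$ is a forest.

Consider an orbifold structure on the ball whose singular set is a non-empty forest, with trivalent vertices and with all ends on the boundary. It contains no bad $2$-suborbifold. By the Orbifold Theorem \cite{BLP} it is the quotient of a manifold by a finite group, so it is not simply connected. This proves the first claim.

Now suppose that there are interior small points. We claim that every arc $c$ as above contains all of them. If $c$ contains one and misses another, then the double of $X_2(c)$ has six small points. If it contains none, then a bend contradicts Lemma \ref{crit} in $X_2(c)$.

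Next, there is no other interior vertex $v$. When there are two interior small points, this is Lemma \ref{crit} in $X$. When there is one, two of the three branches of $\E$ at $v$ would form an arc which misses it.

A small point does not have valence three. When there are two small points, two of its edges would form an arc which misses the other one. When there is one, $\E$ would be a tripod, which is excluded by the Orbifold Theorem as above. So $\E$ lies on an arc through the poles of the small points.

If the arc is not entirely singular, it can be chosen to be unknotted. If it is entirely singular and knotted, then $X_2(c)$ is not simply connected \cite[Theorem C]{GW}. Its universal cover then has small points and at least two boundary components, contrary to Lemma \ref{chain}.
\end{proof}

\subsection{Interior Small Points}

\begin{lemma}\label{intsmall}
If $X$ has an interior small point, then $M$ is elliptic.
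\end{lemma}

\begin{proof}
By \eqref{e:count}, $\ell\le2$. Suppose first that $\ell=2$, or that there are two interior small points. Then $Y_\Theta$ has four small points and $\d X$ has none. There are no hairs, since a free end would have a link of diameter at most $\pi/2$ in $Y_\Theta$, contrary to Lemma \ref{four}.

If $\ell=1$, then $X$ splits along $\d X$ and the arc between the two small points. If $\ell=2$, then the skeleton has label $2$, and there is a single small point $p$. Two edges from $p$ cannot end in the same face. If they did, we could double along the other face, branch over the arc which they form, and double again, obtaining six small points. So $X$ splits along one face and an arc from $p$ to the other.

It remains to treat $\ell=1$ with a single interior small point $p$. Its link is $\Sigma_{s,t}$, and $s,t$ are coprime since $X^\circ$ is simply connected. By \eqref{e:count}, there are $b\le2$ small points on $\d X$. Let $p'$ be the mirror image of $p$ in $DX$. The arc of Lemma \ref{interior} consists of two \emph{rays} from $p$. A ray of label $1$ may be chosen to end wherever is convenient.

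\emph{There is no vertex $\tau$ of type $\ty T$.} Otherwise the tree containing $\tau$ has a second free end $z$. By coprimality, $z$ is not of type $\ty T$.

Suppose that $z$ has type $\ty D$. Then the two rays are edges ending at $\tau$ and $z$. Let $\alpha_1,\alpha_2$ be the angles which they make with a shortest path from $p$ to $\d X$, so that $\alpha_1+\alpha_2=\pi/2$. Along the $i$th ray, the distance to $\d X$ has initial slope at most $-\cos\alpha_i$. By \eqref{e:inrad}, the final slopes are at least $-\sin\theta_0$ and $-\sin(\pi/4)$ respectively. A ray with definitely negative initial slope has bounded length, so \eqref{e:conc} gives
\[\alpha_1\ge\pi/2-\theta_0-o(1),\qquad\alpha_2\ge\pi/4-o(1).\]
This contradicts $\theta_0<\pi/4$.

So $z$ has type $\ty P$ or $\ty Q'$. Consider $p,p',z,\tau$ in $DX$. Up to $o(1)$, the comparison angle $p\tau p'$ is at most $2\theta_0$, and each of the comparison angles $p\tau z$ and $p'\tau z$ is at most $\diam\ty T\le\pi/2-\theta_0$. So Lemma \ref{tetra} applies. It shows that the comparison angle $p\tau p'$ is $2\theta_0+o(1)$, and that $|p\tau|=(1+o(1))|pz|$. Hence the comparison angle $pzp'$ is also $2\theta_0+o(1)$. By \eqref{e:inrad} it is at most $\pi/3+o(1)$, which contradicts $\theta_0>\pi/6$.

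\emph{Suppose there is a vertex of type $\ty D$.} By Lemma \ref{four} in $DX$, we have $b\le1$. By coprimality, all other free ends have type $\ty P$. So there is exactly one hair, and it joins $\ty D$ to $\ty P$. Then $X$ splits along this hair and the ray which does not end on it.

\emph{Suppose there is none.} A tree of hairs has at least two free ends, which are now small. Type $\ty Q'$ is excluded by Lemma \ref{four} in $DX$. So either there is a single hair, with both ends of type $\ty P$, or there are no hairs and $b$ points of type $\ty O$.

If $b=0$, then $X$ splits along $p$ and $\d X$.

Let $b=1$. If one ray ends at the point of type $\ty O$, or can be chosen to, then $X$ splits along this point and the other ray. Otherwise the rays form a singular arc $c$ which misses that point. One of $s,t$ equals $2$, since otherwise the double of $X_3(c)$ has five small points. Then $X$ splits along two arcs: the ray of odd label, and an arc in $\d X$ from the point of type $\ty O$ to the end of the ray of label $2$.

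Let $b=2$. If both rays are singular, they end at the two small points, since otherwise the double of $X_2(c)$ has at least five small points. Suppose that no singular ray ends at a small point. Then at most one ray is singular, and $X$ splits along that ray (or either ray, if there is none) and an arc in $\d X$ joining the two small points. In the remaining case both points have type $\ty O$, and we may take them to be the ends of the rays. Then $X$ matches the model (M3) for the square with labels $s,s,t,t$, divided by the diagonal reflection which preserves these labels.

In every case Proposition \ref{split} or Proposition \ref{model} applies.
\end{proof}

\subsection{No Interior Small Points}

From now on $\E=\emptyset$, and every free end has type $\ty P$.

\begin{lemma}\label{nohair}
If $\E=\emptyset$ and there are no hairs, then $M$ is elliptic.
\end{lemma}

\begin{proof}
A vertex of valence two has type $\ty Q$, so the labels are constant along the maximal arcs of the skeleton. If $\Theta$ is infinite, then $\ell=4$ and there are no small points. By Lemma \ref{growth}, $X$ then matches a Euclidean simplex, which is a finite quotient of $T^3$.

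If $\Theta$ is finite, we may identify $Y_\Theta$ topologically with $S^3$, on which $\Theta$ acts as a linear reflection group. The singularities of $Y_\Theta$ form an invariant set $S$ of $k\le4$ points, each with link $\Sigma_{1,1}$. If $k=0$, then $X$ matches $S^3/\Theta$. If $k=1$, then $X$ splits along the images of that point and its antipode.

Let $k\ge2$. The convex hull $\Pi\subset\rrr^4$ of $S$ is a segment, triangle, quadrilateral or tetrahedron with vertex set $S$. Radial projection from the centroid of $S$ identifies $S^3$ equivariantly with the join $\d\Pi*S^{3-\dim\Pi}$. Using barycentric subdivision, we may replace $\Pi$ by the regular polytope of the same combinatorial type. Then $\Theta$ becomes a subgroup of
\[\zzz_2\times O(3),\qquad S_3\times O(2),\qquad D_4\times O(2)\qquad\text{or}\qquad S_4\times O(1).\]
So $X$ matches the quotient by $\Theta$ of (M2), of (M3) with all $a_i=1$, or of (M4).
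\end{proof}

\begin{lemma}\label{foot}
Suppose that $\E=\emptyset$, that $\Theta=\zzz_2^\ell$, and that $Y_\Theta$ has four small points. Let $v$ be a foot which is not small, whose hair has label $2$, and whose other two edges have labels $2$ and $m$. Then $m=2$.
\end{lemma}

\begin{proof}
The link of $v$ in $Y_\Theta$ is a doubled triangle with sides $\pi/2,\pi/2,2\pi/m$. For $m\ge4$ its diameter is $\pi/2$, contrary to Lemma \ref{four}.

Suppose $m=3$. The two edges lie between the same two faces. Join these faces by two short arcs through the interior, one around each edge. The arcs are isotopic, so their preimages are equivariantly diffeomorphic cohomogeneity one manifolds. The inclusions of their principal orbits therefore have homotopy equivalent fibers.

Each preimage is a bundle over an orbit, whose fiber is the unit sphere of a polar representation of rank two. For label $3$, the principal orbit of this representation is the flag manifold $\mathcal F$ of a projective plane of dimension $2k$, where $k\in\{1,2,4,8\}$. Both faces then have multiplicity $k$. So the two homotopy fibers are
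\[\mathcal F\times\Omega S^{3k+1}\qquad\text{and}\qquad S^k\times S^k\times\Omega S^{2k+1}.\]
The first has a class in $H^k(\,\cdot\,;\zzz_2)$ with non-zero square, and the second does not. This is a contradiction.
\end{proof}

\begin{lemma}\label{hair}
If $\E=\emptyset$ and there is a hair, then $M$ is elliptic.
\end{lemma}

\begin{proof}
We will repeatedly use the following observation. Two disjoint contractible cores in $\d X$ split $X$ if they contain all vertices, and the parts of edges outside them all run from one core to the other. Indeed, those parts are disjoint arcs spanning an annulus in $\d X$.

A free end lies on only one face, so $\ell\le3$ by \eqref{e:count}.

\emph{Let $\ell=1$.} The boundary graph is a forest with at most four small points. Suppose that it has a trivalent vertex, and hence at least three free ends. By Lemma \ref{four} in $DX$, that vertex is not of type $\ty R$, and there are only three small points. So the forest is a tripod, with all labels equal to $2$. Then $X$ splits along one leg and an arc in the face joining the ends of the other two legs.

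If there is no trivalent vertex, then all vertices are small. The forest lies on a simple closed curve in $\d X$ which passes through them in linear directions. Divide the vertices into two sets, each consisting of one vertex or of two consecutive vertices. Then $X$ splits along the corresponding points or arcs of the curve.

\emph{Let $\ell=3$.} By \eqref{e:count}, $\Theta=\zzz_2^3$ and a free end is the only small point. So there is a single hair, and by Lemma \ref{foot} all labels equal $2$. Then $X$ splits along the hair and the face which does not contain its foot.

\emph{Let $\ell=2$.} The skeleton is a circle, and $\Theta$ is dihedral of order $2m$. Suppose $m\ge3$. By \eqref{e:count}, there is only one small point off the circle, so there is a single hair. The circle has no vertex of type $\ty Q$, so the foot is its only vertex, with labels $(m,m,2)$. By Lemma \ref{links}, $m=3$ and the foot is not small. Thus $X$ matches (M5).

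Now let $m=2$. By \eqref{e:count}, there are one or two small points off the circle.

Suppose that there are two. Then $Y_\Theta$ has four small points, and none lies over the circle. By Lemma \ref{four} there is no trivalent vertex off the circle, so all hairs have label $2$. By Lemma \ref{foot}, so do all edges of the circle. If the two points lie in the same face, then $X$ splits along the other face and an arc joining the two points. We take this arc to be the edge between them if there is one. If they lie in different faces, join each to the circle by its hair or, for type $\ty O$, by an arc in its face. Then $X$ splits along these two arcs.

Suppose finally that there is one. Then there is a single hair, and all labels equal $2$. If the foot is not small, the circle has at most two further vertices, both of type $\ty Q$. Then $X$ splits along the hair and a point or edge of the circle containing those vertices. If the foot has type $\ty R$, there is at most one further vertex, of type $\ty Q$. Then $X$ matches a quotient of (M3), for the triangle with labels $2,2,1$ or the square with labels $2,2,1,1$. The quotient is by the label-preserving reflection of $\Pi$ together with a reflection in $O(2)$.

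In every case Proposition \ref{split} or Proposition \ref{model} applies.
\end{proof}

Lemmas \ref{interior}, \ref{intsmall}, \ref{nohair} and \ref{hair} together give the last case of the Main Theorem \ref{main}.

\begin{proposition}\label{case3}
If $\d X\ne\emptyset$ and any two closed faces of $X$ meet, then $M$ is elliptic. \qed
\end{proposition}

\end{document}
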